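\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,booktabs}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{problem}[theorem]{Problem}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\T}{^{\top}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\conv}{conv}
\DeclareMathOperator{\Hess}{Hess}

\title{Equal-Weight Cubature on Arbitrary Closed Manifolds\\ with an Absolute Constant}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $D_L$ be the number of Laplace eigenvalues at most $L^2$ on a closed connected Riemannian manifold of dimension at least two. Equal-weight cubature formulas that are exact for the corresponding eigenfunctions are known to exist with $CD_L$ nodes, where $C$ depends on the manifold. We prove that, for all large $L$, one absolute constant works for every manifold in every dimension. No symmetry is assumed. More generally, every Borel measure of integer mass that dominates $CD_L$ times the normalized volume agrees, on these eigenfunctions, with a sum of unit point masses. The proof combines an alternating correction scheme, in which two families of nodes absorb each other's rounding errors, with a vector-balancing lemma whose tolerance grows as vectors are processed.
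\end{abstract}

\section{Introduction}

A design is a cubature formula in which all nodes have the same weight. Designs were introduced on spheres by Delsarte, Goethals and Seidel \cite{DGS}, and Seymour and Zaslavsky \cite{SZ} proved that they exist on path-connected spaces. The main quantitative question is how many nodes they need.

Let $X$ be a closed connected Riemannian manifold of dimension $d\ge2$, with normalized volume $\sigma$. Let $\Pi_L$ be the span of the Laplace eigenfunctions with eigenvalue at most $L^2$, and put $D_L=\dim\Pi_L$. An \emph{$L$-design} of size $N$ is a list of points $x_1,\dots,x_N$, not necessarily distinct, such that
\[
\frac1N\sum_{i=1}^Nf(x_i)=\int_Xf\,d\sigma\qquad(f\in\Pi_L).
\]
If unequal positive weights are allowed, Carath\'eodory's theorem gives a formula with at most $D_L$ nodes, whatever the manifold. It is natural to ask whether equal weights cost more than a universal factor.

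\begin{problem}\label{prob}
Is there a constant $C$, independent of $X$ and of $d$, such that $L$-designs with at most $CD_L$ nodes exist for all large $L$?
\end{problem}

Bondarenko, Radchenko and Viazovska \cite{BRV} proved the Korevaar--Meyers conjecture \cite{KM} that $C_dt^d$ nodes suffice for polynomials of degree $t$ on $S^d$. Their theorem was extended to algebraic manifolds by Etayo, Marzo and Ortega-Cerd\`a \cite{EMO}, to closed Riemannian manifolds by Gariboldi and Gigante \cite{GG}, and to doubling weights on spheres by Dai and Feng \cite{DF}. These proofs use partitions into small cells, Marcinkiewicz--Zygmund inequalities and topological degree. Their constants depend on the dimension, and on the manifold or the weight. Explicit constants have recently been obtained on $S^2$ \cite{XX,S2a,S2b}. Kane \cite{Kane} gave the dimension-free bound $M(M-1)$ for an $M$-dimensional invariant space of mean-zero functions on a path-connected homogeneous space. He conjectured that $O(M)$ nodes suffice in that setting.

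We answer Problem~\ref{prob} affirmatively, in a form that allows arbitrary measures.

\begin{theorem}\label{thm:main}
There is an absolute constant $C_0$ with the following property. For every closed connected Riemannian manifold $X$ of dimension $d\ge2$ there is $L_0=L_0(X)$ such that, if $L\ge L_0$ and $\nu$ is a Borel measure on $X$ with
\[
\nu\ge C_0D_L\,\sigma,\qquad N:=\nu(X)\in\mathbb N,
\]
then there are $x_1,\dots,x_N\in X$ with $\sum_if(x_i)=\int_Xf\,d\nu$ for all $f\in\Pi_L$.
\end{theorem}

Taking $\nu=N\mu$ gives the following statement.

\begin{corollary}\label{cor:main}
Let $L\ge L_0(X)$, and let $\mu$ be a probability measure with $\mu\ge m\sigma$ for some $m>0$. For every $N\ge C_0D_L/m$, there is an equal-weight formula for $\mu$ with $N$ nodes that is exact on $\Pi_L$. In particular, $L$-designs of every size $N\ge C_0D_L$ exist.
\end{corollary}

The measure $\mu$ need not be doubling or absolutely continuous, and $L_0$ does not depend on it. Table~\ref{tab} compares this result with earlier ones.

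\begin{table}[ht]
\centering\small
\caption{Sufficient numbers of nodes for equal-weight cubature. Here $D$ is the dimension of the space of test functions.}\label{tab}
\smallskip
\begin{tabular}{llll}
\toprule
Source & Space & Measure & Nodes\\
\midrule
\cite{Kane} & homogeneous & invariant & $D^2$\\
\cite{BRV} & $S^d$ & uniform & $C_d\,D$\\
\cite{GG} & closed manifold & $\sigma$ & $C_X\,D$\\
Corollary~\ref{cor:main} (large $L$) & closed manifold & any $\mu\ge m\sigma$ & $C_0D/m$, with $C_0$ absolute\\
\bottomrule
\end{tabular}
\end{table}

The proof uses no partition of $X$. We first place $O(D_L)$ pairs of nodes on short geodesic arcs. An alternating correction scheme shows that these nodes can realize every moment vector in a certain convex set. That set is too thin in the low-frequency directions, so we enlarge it with $O(D_L)$ further nodes, each of which has two possible positions. The enlarged set absorbs the error made in rounding any positive measure to integer weights.

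The balancing tools rest on the recent proof of the Koml\'os conjecture by Guo, Fang and Lu \cite{GFL}, in the form given by Karingula and Lovett \cite{KL}. We prove the versions that we need in Section~\ref{sec:prelim}. Section~\ref{sec:scheme} describes the correction scheme, and Section~\ref{sec:analysis} proves Theorem~\ref{thm:main}.

\section{Preliminaries}\label{sec:prelim}

\subsection{Notations and Basic Facts}

We write $a\lesssim b$ if $a\le Cb$ for an absolute constant $C$. Constants denoted by $C_X$ may depend on $X$ but not on $L$. The Loewner order is $\preceq$, and $\|\cdot\|$ is the operator norm. For $\Sigma\succ0$ we call $v\T\Sigma^{-1}v$ the \emph{leverage} of $v$ with respect to $\Sigma$. Throughout, $\eta=6^{-4}$.

The next definition measures the size of a convex set by the Fisher information of a density that it supports. Fisher information was used for balancing by Smirnov and Vershynin \cite{SV}; see also \cite{AS} and the work of Jain and of Bandeira described in \cite{KL}. The auxiliary labels come from \cite{KL}.

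\begin{definition}[Admissible pair]\label{def}
Let $K\subset\R^m$ be convex and $\Sigma\succ0$. The pair $(K,\Sigma)$ is \emph{admissible} if there are a finite set of labels $b\in\R^q$, with $q\ge0$, nonnegative functions $h_b\in H^1(\R^m)$, and a convex set $\mathcal C\subset\R^m\times\R^q$ such that:
\begin{enumerate}
\item[(1)] $\sum_bh_b(y)^2\,dy\otimes\delta_b$ is a probability measure concentrated on $\mathcal C$, and it has a barycenter of the form $(0,\bar b)$;
\item[(2)] $(y,\bar b)\in\mathcal C$ implies $y\in K$;
\item[(3)] $\sum_b\int(\partial_wh_b)^2\le w\T\Sigma^{-1}w$ for all $w\in\R^m$.
\end{enumerate}
\end{definition}

In finite dimension, the barycenter of a probability measure concentrated on a convex set lies in that set. Hence $0\in K$. Admissibility is preserved when $\Sigma$ is decreased.

\begin{lemma}\label{lem:basic}
Let $(K,\Sigma)$ and $(K',\Sigma')$ be admissible.
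\begin{enumerate}
\item[(1)] The pair $(K\times K',\Sigma\oplus\Sigma')$ is admissible.
\item[(2)] If $T$ is linear and surjective, then $(TK,T\Sigma T\T)$ is admissible.
\item[(3)] If $u_1,\dots,u_n$ span $\R^m$, then $\bigl(\sum_i[-u_i,u_i],\ 4\pi^{-2}\sum_iu_iu_i\T\bigr)$ is admissible.
\end{enumerate}
\end{lemma}

\begin{proof}
For (1), take the product measure. The mixed term in Definition~\ref{def}(3) vanishes because $\int h_b\,\partial_wh_b=0$.

For (2), choose coordinates in which $T(y,z)=y$, and put $H_b(y)^2=\int h_b(y,z)^2\,dz$. For every $w'$ we have $\partial_w(H_b^2)=2\int h_b\,\partial_{(w,w')}h_b\,dz$. Cauchy--Schwarz gives
\[
(\partial_wH_b)^2\le\int(\partial_{(w,w')}h_b)^2\,dz .
\]
Integrate, sum over $b$ and minimize over $w'$. The minimum of the quadratic form $\Sigma^{-1}$ over $(w,w')$ is $w\T(T\Sigma T\T)^{-1}w$. The required convex set is $(T\times\mathrm{id})\mathcal C$.

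The function $h(y)=\cos(\pi y/2)$ on $[-1,1]$ shows that $([-1,1],4\pi^{-2})$ is admissible. Thus (3) follows from (1) and (2).
\end{proof}

\subsection{Vector Balancing with a Growing Tolerance}

The following lemma uses the splitting operator of \cite{KL}, which is a form of Banaszczyk's transform \cite{Ban,GFL}. We add a convolution after the split. As in Stam's inequality \cite{Stam}, the convolution increases $\Sigma$, so that each processed vector makes room for later ones.

\begin{lemma}[Growth]\label{lem:growth}
Let $(K,\Sigma)$ be admissible and let $v\T\Sigma^{-1}v\le\eta$. Then there is an admissible pair $(K',\Sigma+\pi^{-2}vv\T)$ with $K'\subset(K+v)\cup(K-v)$.
\end{lemma}

\begin{proof}
Put $h_b^\pm(y)=h_b(y\pm3v)$, and add one label coordinate by setting
\[
g_{(b,0)}=2^{-1/2}\max(h_b^+,h_b^-),\qquad g_{(b,1)}=2^{-1/2}\min(h_b^+,h_b^-).
\]
These functions define a probability measure with barycenter $(0,\bar b,\beta)$, where $\beta\le1/2$. They satisfy the bound in Definition~\ref{def}(3), because taking the maximum and minimum only permutes the two gradients almost everywhere. Moreover,
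\[
\sum_b\int\bigl|(h_b^+)^2-(h_b^-)^2\bigr|\le12\sum_b\int h_b|\partial_vh_b|\le12\sqrt\eta=\tfrac13,
\]
so $\beta\ge5/12$.

Now add to $y$ an independent vector $\tau v$, where $\tau$ has density $2\cos^2(\pi\tau)$ on $[-\frac12,\frac12]$. The barycenter does not change. Apply the calculations of Lemma~\ref{lem:basic}(1) and (2) to the map $(y,\tau)\mapsto y+\tau v$. They show that the new measure satisfies Definition~\ref{def}(3) with the matrix $\Sigma+\pi^{-2}vv\T$.

The new measure is concentrated on $\mathcal C'=\conv(\mathcal C_0\times\{0\}\cup\mathcal C_1\times\{1\})$, where
\[
\mathcal C_0=\{z:z+s(v,0)\in\mathcal C\text{ for some }|s|\le\tfrac72\},\qquad
\mathcal C_1=\{z:z+s(v,0)\in\mathcal C\text{ for all }|s|\le\tfrac52\}.
\]
Both sets are convex. Define $K'=\{y:(y,\bar b,\beta)\in\mathcal C'\}$.

If $y\in K'$, then $(y,\bar b)=(1-\beta)z_0+\beta z_1$ with $z_i\in\mathcal C_i$. Hence there is $|s_0|\le7/2$ such that $y+sv\in K$ for all $s$ in the interval
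\[
(1-\beta)s_0+\beta[-\tfrac52,\tfrac52].
\]
This interval has length $5\beta>2$. Its left endpoint is at most $\frac72-6\beta\le1$, and likewise its right endpoint is at least $-1$. It therefore contains $1$ or $-1$.
\end{proof}

\begin{corollary}\label{cor:round}
Let $(K,\Sigma)$ be admissible.
\begin{enumerate}
\item[(1)] If $v_1,\dots,v_n$ have leverage at most $\eta$, then $\sum_i\varepsilon_iv_i\in K$ for some signs $\varepsilon_i$.
\item[(2)] Let $p_1,\dots,p_n\ge0$ be divided into groups, each with an integer sum. Suppose that $u_i-u_j$ has leverage at most $\eta$ whenever $i$ and $j$ are in the same group. Then there are integers $p_i'\ge0$ with the same group sums such that $\sum_i(p_i-p_i')u_i\in\overline K$.
\end{enumerate}
\end{corollary}

\begin{proof}
Repeated use of Lemma~\ref{lem:growth} gives an admissible set contained in $K+\sum_i\{\pm v_i\}$. This set contains $0$, which proves (1).

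For (2) we round binary digits, as in \cite{LSV}. Suppose first that all $p_i$ lie in $2^{-l}\mathbb Z$, with $l\ge1$. In each group, an even number of the $2^lp_i$ are odd. Pair these indices, and apply (1) to the differences $u_i-u_j$ of the pairs. Moving mass $2^{-l}$ within each pair, in the direction given by its sign, produces nonnegative numbers in $2^{-l+1}\mathbb Z$ with an error in $2^{-l}K$. The total error over all digits lies in $K$, since $K$ is convex and contains $0$. The general case follows by approximation, because there are only finitely many possible vectors $p'$.
\end{proof}

\subsection{Selection of a Small Sample}

We need to control a Gram matrix and a linear functional of a sample at the same time. The matrix part is a Kadison--Singer type statement \cite{MSS}. Akbas and Sra \cite{AS} derived such statements, with side constraints, from Gaussian densities weighted by determinants. For positive matrices a one-sided weight suffices, and it gives a short proof.

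\begin{lemma}\label{lem:halve}
Let $n$ be even and $0<\theta\le1$. Let $A_1,\dots,A_n\succeq0$ satisfy $\sum_iA_i\preceq I$ and $\tr A_i\le\theta$, and let $t_1,\dots,t_n\in\R^n$ satisfy $|t_i|^2\le\theta$. Then there are signs with $\sum_i\varepsilon_i=0$ and
\[
\Bigl\|\sum_i\varepsilon_iA_i\Bigr\|\le1000\sqrt\theta,\qquad
\Bigl|\sum_i\varepsilon_it_i\Bigr|_\infty\le200\sqrt\theta .
\]
\end{lemma}

\begin{proof}
Put $a=200$ and $\rho=a\sqrt\theta$. On the convex set $\Omega=\{s\in\R^n:\sum_is_iA_i\prec\rho I\}$, consider the probability density
\[
f(s)\propto\det\Bigl(\rho I-\sum_is_iA_i\Bigr)^4e^{-|s|^2/(2a^2)} .
\]
Write $R=(\rho I-\sum_is_iA_i)^{-1}$ and $\alpha_i=\tr(RA_i)$, so that $-\partial_i\log f=4\alpha_i+s_i/a^2$. The product of $R$ and the determinant is polynomial in $s$. The fourth power therefore makes all expressions below integrable and removes all boundary terms.

Fix a unit vector $z$ and put $g=z\T Rz$. Then $\partial_ig=z\T RA_iRz\ge0$ and $\partial_i^2g\le2\alpha_i\,\partial_ig$. Integration by parts gives
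\[
\E\,\partial_i^2g=\E\bigl[(4\alpha_i+s_i/a^2)\,\partial_ig\bigr],
\]
and hence $\E[s_i\,\partial_ig]\le0$. Since
\[
\sum_is_i\,\partial_ig=\rho|Rz|^2-g\ge\rho g^2-g,
\]
we obtain $\rho\,\E g^2\le\E g$, and so $(\E g^2)^{1/2}\le1/\rho$. Diagonalizing $A_i$ and using Minkowski's inequality gives $(\E\alpha_i^2)^{1/2}\le\theta/\rho=\sqrt\theta/a$. Two further integrations by parts give
\[
\E s_i=-4a^2\,\E\alpha_i\in[-4\rho,0],\qquad
\E(\partial_i\log f)^2=a^{-2}+4\,\E\tr(RA_iRA_i)\le5a^{-2}.
\]
Thus $K=\Omega-\E s$, with the translate of $\sqrt f$, forms an admissible pair $(K,\Sigma)$ with $(\Sigma^{-1})_{ii}\le5/(4a^2)$. Every $s\in K$ satisfies $\sum_is_iA_i\preceq5\rho I$.

Pair the indices. For each pair $\{i,j\}$, consider the vector $(e_i-e_j,\ e_j-e_i,\ t_i-t_j)$. By Lemma~\ref{lem:basic}, its leverage for the admissible set $K\times K\times[-\rho,\rho]^n$ is at most $(10+\pi^2)/a^2<\eta$. Corollary~\ref{cor:round}(1) completes the proof.
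\end{proof}

Let $\varphi:X\to\R^M$ be continuous, with $\int\varphi\,d\sigma=0$ and $\int\varphi\varphi\T d\sigma=I$. No nonzero linear functional is nonnegative on all of $\varphi(X)$, so $0$ is interior to $\conv\varphi(X)$. Hence
\[
\gamma(y)=\min\Bigl\{\mu(X):\ \mu\ge0,\ \int\varphi\,d\mu=y\Bigr\}
\]
is finite, sublinear and continuous on $\R^M$. The next lemma uses repeated halving, as in \cite{NOU}.

\begin{lemma}[Selection]\label{lem:select}
Suppose that $|\varphi|^2\le\kappa$ on $X$. Let $z$ be a random element that determines:
\begin{itemize}
\item a matrix $A(z)\succeq0$ with $\tr A(z)\le\kappa$ and $\E A\preceq I$;
\item a point $x(z)\in X$ with law $\sigma$;
\item a vector $c(z)$ with $\gamma(c(z))\le2$ and $\E c=0$.
\end{itemize}
For each $\zeta\in(0,\frac12)$ there is $C(\zeta)$ such that, for every integer $n\ge C(\zeta)\kappa$, some values $z_1,\dots,z_n$ satisfy
\[
\Bigl\|\frac1n\sum_iA(z_i)-\E A\Bigr\|\le\zeta,\qquad\gamma\Bigl(-\sum_ic(z_i)\Bigr)\le2n .
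\]
\end{lemma}

\begin{proof}
Put $\hat A=A\oplus\varphi(x)\varphi(x)\T$ and $\hat c=c+\varphi(x)$. Then $\tr\hat A\le2\kappa$ and $|\hat c|^2\le9\kappa$. For a list of values of $z$, denote the averages of $\hat A$ and $\hat c$ by $\bar A$ and $u$. By the law of large numbers, some list of length $2^kn$ has $\|\bar A-\E\hat A\|\le\zeta/2$ and $\gamma(-u)\le1/2$.

Consider a list of even length $n'\ge n$ with $\|\bar A-\E\hat A\|\le1/2$. Let $\Phi$ be the matrix with columns $\varphi(x_i)$, so that $\Phi\Phi\T\succeq(n'/2)I$. Apply Lemma~\ref{lem:halve} with
\[
A_i=\hat A(z_i)/(2n'),\qquad t_i=\Phi\T(\Phi\Phi\T)^{-1}\hat c(z_i),\qquad\theta=18\kappa/n',
\]
and keep the entries with $\varepsilon_i=1$. Put $\delta=200\sqrt\theta$. The average $\bar A$ changes by at most $10\delta$. The new average of $\hat c$ is
\[
u'=u+\frac1{n'}\sum_l\tau_l\,\varphi(x_l),\qquad\tau=\sum_i\varepsilon_it_i,\qquad|\tau_l|\le\delta .
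\]
Therefore
\[
-u'=(1+\delta)(-u)+\frac1{n'}\sum_l\bigl[(\delta-\tau_l)\varphi(x_l)+\delta\,c(z_l)\bigr],
\]
and so $\gamma(-u')+4\le(1+\delta)(\gamma(-u)+4)$.

Over the $k$ halvings, the sum of the numbers $\delta$ is $O(\sqrt{\kappa/n})$. If $C(\zeta)$ is large, all halvings can thus be carried out, and the final list has $\|\bar A-\E\hat A\|\le\zeta$ and $\gamma(-u)\le1$. Finally, $-\sum_ic(z_i)=-nu+\sum_i\varphi(x_i)$.
\end{proof}

\section{The Alternating Correction Scheme}\label{sec:scheme}

Let $\psi_1,\dots,\psi_k:I_0\to\R^M$ be $C^1$ curves, where $I_0=[-\delta,\delta]$. For an interval $I\subset I_0$ with left and right halves $I^-$ and $I^+$, let $m_i(I)$ be the mean of $\psi_i$ over $I$. Put
\[
u_i(I)=\frac{2}{|I|}\bigl(m_i(I^+)-m_i(I^-)\bigr),\qquad v_i(I)=\frac{|I|}4\,u_i(I).
\]
The vector $u_i(I)$ is a weighted mean of $\psi_i'$ over $I$, and
\begin{equation}\label{eq:halves}
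m_i(I^\pm)=m_i(I)\pm v_i(I).
\end{equation}

We place two nodes on each curve and confine each of them to a shrinking interval. When the intervals of one family are halved, the rounding error is passed to the other family. Identity \eqref{eq:halves} is exact, so no nonlinear remainder appears.

\begin{proposition}\label{prop:absorb}
Suppose that $G\succ0$ and that, for all choices of intervals $I_i\subset I_0$,
\[
\sum_iu_i(I_i)u_i(I_i)\T\succeq G,\qquad\max_i\,u_i(I_i)\T G^{-1}u_i(I_i)\le\eta/40 .
\]
Put $K_0=\sum_i[-v_i(I_0),v_i(I_0)]$. Then $(K_0,\delta^2\pi^{-2}G)$ is admissible. Moreover, every $y\in2\sum_im_i(I_0)+K_0$ has the form
\[
y=\sum_i\bigl(\psi_i(s_i)+\psi_i(s_i')\bigr),\qquad s_i,s_i'\in I_0 .
\]
\end{proposition}

\begin{proof}
Admissibility follows from Lemma~\ref{lem:basic}(3). For the second claim we maintain a representation
\begin{equation}\label{eq:state}
y=\sum_i\bigl(m_i(I_i)+\theta_iv_i(I_i)\bigr)+\sum_im_i(J_i),\qquad|\theta_i|\le1 .
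\end{equation}
Here all $I_i$ have one length $\ell$, and all $J_i$ have one length, equal to $\ell$ or $\ell/2$. Initially $I_i=J_i=I_0$.

By \eqref{eq:halves}, the $i$th term of the first sum is a convex combination of $m_i(I_i^+)$ and $m_i(I_i^-)$. These two vectors differ by $\ell u_i(I_i)/2$. The set $Z=\sum_i[-v_i(J_i),v_i(J_i)]$ is admissible with the matrix $4\pi^{-2}(\ell/8)^2G$. With respect to this matrix, each difference has leverage at most $4\pi^2\eta/40<\eta$.

Corollary~\ref{cor:round}(2), with groups of size two, selects a half $I_i'$ of each $I_i$ such that
\[
y-\sum_im_i(I_i')-\sum_im_i(J_i)\in Z .
\]
This is a representation of the form \eqref{eq:state}, with $(J_i,I_i')$ in place of $(I_i,J_i)$. We repeat the step. The intervals of each family are nested and their lengths tend to zero. Passing to the limit in \eqref{eq:state} proves the claim.
\end{proof}

\section{Analysis on a Closed Manifold}\label{sec:analysis}

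Let $1,\varphi_1,\dots,\varphi_M$ be an $L^2(\sigma)$-orthonormal basis of $\Pi_L$ consisting of real eigenfunctions. Thus $M=D_L-1$, and the eigenvalues of the $\varphi_i$ are $0<\lambda_1\le\dots\le\lambda_M\le L^2$. Put
\[
\varphi=(\varphi_1,\dots,\varphi_M)\T,\qquad\Lambda=\diag(\lambda_i/L^2),\qquad B_r=\min(I,r^2\Lambda),
\]
where the minimum is taken along the diagonal. For a unit tangent vector $(x,e)$, define
\[
\psi(s)=\varphi\bigl(\exp_x(s\sqrt d\,e/L)\bigr).
\]
We choose $(x,e)$ according to the Liouville probability measure, which is invariant under the geodesic flow. The speed $\sqrt d/L$ is what removes the dimension from the estimates below.

\subsection{Estimates along Geodesics}

We use two standard results. The first is the local Weyl law with derivatives \cite{Hor,Xu}. For $k=0,1,2$, as $T\to\infty$ and uniformly in $(x,e)$,
\begin{equation}\label{eq:weyl}
\sum_{0<\lambda_i\le T^2}\Bigl|\frac{d^k}{ds^k}\varphi_i(\exp_xse)\big|_{s=0}\Bigr|^2=(a_k+o(1))\,D_T\,T^{2k}.
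\end{equation}
Here $a_0=1$, $a_1=\frac1{d+2}$ and $a_2=\frac3{(d+2)(d+4)}$, and $D_T$ is asymptotic to a positive multiple of $T^d$.

The second follows from the short-time expansion of the heat kernel $h_t$ \cite[Theorem~2.30]{BGV}. For small $t$ and all $x$,
\begin{equation}\label{eq:heat}
h_t(x,y)\,d\mathrm{vol}(y)\le2\,(\exp_x)_*\mathcal N(0,2tI)+C_Xt^2\,d\sigma(y).
\end{equation}

\begin{lemma}\label{lem:geo}
There is $r_0=r_0(X)>0$ such that the following hold for all large $L$.
\begin{enumerate}
\item[(1)] For all $(x,e)$ and $s$, for $k=0,1,2$ and for $0<\tau\le1$,
\[
\sum_{i:\ \Lambda_{ii}\le\tau^2}|\psi_i^{(k)}(s)|^2\le4M\tau^{2k+1}.
\]
\item[(2)] $\E\,\psi'(s)\psi'(s)\T=\Lambda$ and $\E\,\psi''(s)\psi''(s)\T\preceq4\Lambda$.
\item[(3)] For $0<r\le r_0L$,
\[
\frac1{72}B_r\preceq\frac1r\int_0^r\E\,(\psi(s)-\psi(0))(\psi(s)-\psi(0))\T ds\preceq8B_r .
\]
\end{enumerate}
\end{lemma}

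\begin{proof}
(1) Put $T=\tau L$. If $T$ exceeds a large constant $T_0(X)$, the claim follows from \eqref{eq:weyl}, because $d^ka_k\le3$ and $D_T/M$ is close to $\tau^d\le\tau$. If $T<\sqrt{\lambda_1}$, the sum is empty. In the remaining range the sum is at most $C_X\tau^{2k}$, whereas $M\tau\ge M\sqrt{\lambda_1}/L\to\infty$ since $d\ge2$.

(2) Let $f=\langle p,\varphi\rangle$. Averaging over $e$ gives
\[
\E\langle p,\psi'\rangle^2=L^{-2}\|\nabla f\|_2^2=p\T\Lambda p,\qquad
\E\langle p,\psi''\rangle^2\le L^{-4}\bigl(\|\Delta f\|_2^2+2\|\Hess f\|_2^2\bigr).
\]
Bochner's formula gives $\|\Hess f\|_2^2\le\|\Delta f\|_2^2+C_X\|\nabla f\|_2^2$. Also $\|\Delta f\|_2\le L\|\nabla f\|_2$. The second bound follows for large $L$.

(3) Put $F(s)=\E\langle p,\psi(s)-\psi(0)\rangle^2$, and let $\bar F$ be the mean of $F$ over $[0,r]$. We have $F(s)\le s^2p\T\Lambda p$ and $F(s)\le4|p|^2$. Split $p$ according to whether $r^2\Lambda_{ii}\le1$, and apply one of these bounds to each part. This gives the upper estimate.

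By invariance under the flow, $\sqrt F$ is even and subadditive. For $0\le s\le r$, averaging $F(s)\le2F(u)+2F(s-u)$ over $u\in[0,r]$ gives $F(s)\le6\bar F$. Hence, for all $s\ge0$,
\[
F(s)\le6\lceil s/r\rceil^2\bar F\le12(1+s^2/r^2)\bar F .
\]
Take $t=r^2/L^2$. Under $\mathcal N(0,2tI)$ the direction is uniform, and the length corresponds to a parameter $s$ with $\E s^2=2r^2$. Thus \eqref{eq:heat} gives
\[
2\sum_i(1-e^{-t\lambda_i})p_i^2=\iint h_t(x,y)(f(x)-f(y))^2\,d\mathrm{vol}(y)\,d\sigma(x)\le72\bar F+C_Xt^2|p|^2 .
\]
The left side is at least $\frac54p\T B_rp$, and $p\T B_rp\ge\min(1,t\lambda_1)|p|^2$. If $r_0$ is small, the last term on the right is therefore at most $\frac14p\T B_rp$. This proves the lower estimate.
\end{proof}

Let $\ell(i)\ge0$ be the integer with $4^{-\ell(i)-1}<\Lambda_{ii}\le4^{-\ell(i)}$. Put
\[
w_j=2^{-j/2},\qquad W=\diag(w_{\ell(i)})\preceq I .
\]
Summing Lemma~\ref{lem:geo}(1) over the dyadic ranges gives, for all $(x,e)$ and $s$,
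\begin{equation}\label{eq:point}
\psi\T W^{-1}\psi\lesssim M,\qquad(\psi')\T(W\Lambda)^{-1}\psi'\lesssim M,\qquad(\psi'')\T\Lambda^{-1}\psi''\lesssim M .
\end{equation}
Indeed, the range $\ell(i)=\ell$ contributes $O(2^{-\ell/2}M)$ to each expression.

Let $J$ be the largest integer with $2^J\le r_0L$, and abbreviate $E_j=B_{2^j}$. Then $E_0=\Lambda$ and $E_j\preceq E_{j+1}\preceq4E_j$. For large $L$ we also have
\begin{equation}\label{eq:last}
\varphi(x)\T(WE_J)^{-1}\varphi(x)\lesssim M\qquad(x\in X).
\end{equation}
The coordinates on which $E_J$ equals $1$ are covered by \eqref{eq:point}. The others have $\lambda_i\le4/r_0^2$, so their number is bounded independently of $L$. On each of them $E_J\ge r_0^2\lambda_1/4$ and $W^{-1}\le C_X\sqrt L$. Their total contribution is at most $C_X\sqrt L\le M$.

\subsection{Choice of Arcs and Steps}

Fix $\delta=1/10$. We use two kinds of objects.
\begin{itemize}
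\item An \emph{arc} is a curve $\psi$ restricted to $I_0=[-\delta,\delta]$. It carries two nodes, and its center is $c=2m(I_0)$.
\item A \emph{step of level $j$} is a curve $\psi$ together with a number $s\in[0,2^j]$. It carries one node, which may be placed at either end. With
\[
c=\tfrac12(\psi(s)+\psi(0)),\qquad v=\tfrac12(\psi(s)-\psi(0)),
\]
the node contributes $c+v$ or $c-v$.
\end{itemize}
Every step of level $j$ satisfies
\begin{equation}\label{eq:steplev}
v\T(WE_j)^{-1}v\lesssim M .
\end{equation}
To see this, use the first bound in \eqref{eq:point} on the coordinates where $E_j=1$. On the other coordinates, write $v=\frac12\int_0^s\psi'$ and use the second bound.

\begin{proposition}\label{prop:sample}
There are absolute constants $C_1,c_1>0$ with the following property. For large $L$ and every integer $n\ge C_1M$, there is a list of $n$ arcs and steps in total, with steps of levels $0,\dots,J$, such that:
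\begin{enumerate}
\item[(1)] $\sum_{\mathrm{arcs}}u_i(I_i)u_i(I_i)\T\succeq n\Lambda/20$ for all choices of intervals $I_i\subset I_0$;
\item[(2)] $\sum_{\mathrm{steps\ of\ level}\,\le j}vv\T\succeq c_1nWE_j$ for $0\le j\le J$;
\item[(3)] the sum $\mathbf c$ of all centers satisfies $\gamma(-\mathbf c)\le2n$.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $S=1+\sum_{j=0}^Jw_j$, so that $2\le S\le9/2$. Choose $(x,e)$ by the Liouville measure. Independently, choose an arc with probability $1/S$, or a step of level $j$ with probability $w_j/S$. In the second case, take $s$ uniform in $[0,2^j]$. The point $x$ has law $\sigma$, and the center satisfies $\gamma(c)\le2$ and $\E c=0$.

We define a block-diagonal matrix $A$ with blocks indexed by $0,\dots,J$ and by three further symbols $\mathrm{hi}$, $\mathrm{I}$ and $\mathrm{II}$. Blocks that are not specified are zero.

For an arc, put $H=\delta\int_{I_0}\psi''(\psi'')\T ds$ and
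\[
A_{\mathrm I}=\Lambda^{-1/2}\psi'(0)\psi'(0)\T\Lambda^{-1/2},\qquad A_{\mathrm{II}}=\Lambda^{-1/2}H\Lambda^{-1/2}.
\]
For a step of level $j$, let $P_j$ be the projection onto the coordinates with $\ell(i)\ge j-40$. Split $v=a+b$ with $a=P_jv$, and put
\[
A_j=\tilde a\tilde a\T,\quad\tilde a=(w_jE_j)^{-1/2}a,\qquad
A_{\mathrm{hi}}=\tilde b\tilde b\T,\quad\tilde b=W^{-1/2}b .
\]
The block $\mathrm{hi}$ is shared by all levels. On the range of $P_j$ we have $W\le2^{20}w_j$, and on its complement $E_j=1$. Hence \eqref{eq:point} and \eqref{eq:steplev} give $\tr A\lesssim M$.

By Lemma~\ref{lem:geo}(2) and (3),
\[
\E A_{\mathrm I}=\frac IS,\qquad\E A_{\mathrm{II}}\preceq\frac{8\delta^2}SI,\qquad
\frac{P_j}{288S}\preceq\E A_j\preceq\frac{2P_j}S,
\]
and
\[
\E A_{\mathrm{hi}}\preceq\frac2S\,\diag\Bigl(\sum_{j>\ell(i)+40}\frac{w_j}{w_{\ell(i)}}\Bigr)\preceq5\cdot2^{-20}I .
\]
In particular $\E A\preceq I$. Apply Lemma~\ref{lem:select} with $\zeta=10^{-5}$ and with $\kappa$ an absolute multiple of $M$. This gives a list that satisfies (3).

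For an arc and an interval $I\subset I_0$, the vector $u(I)$ is a weighted mean of $\psi'$. Hence $\langle p,u(I)-\psi'(0)\rangle^2\le p\T Hp$, and
\[
\langle p,u(I)\rangle^2\ge\tfrac12\langle p,\psi'(0)\rangle^2-p\T Hp .
\]
Summing over the selected arcs gives at least
\[
n\Bigl(\frac1{2S}-\frac{8\delta^2}S-\frac32\zeta\Bigr)p\T\Lambda p\ge\frac n{20}\,p\T\Lambda p,
\]
which proves (1).

For (2), use $\langle p,v\rangle^2\ge\frac12\langle p,a\rangle^2-\langle p,b\rangle^2$. The block $l$ gives
\[
\sum_{\text{level }l}\langle p,a\rangle^2\ge\frac n{2000}\,w_l\,p\T E_lP_l\,p .
\]
We also have $\sum_{l\le j}w_lE_lP_l\succeq\frac14WE_j$. Indeed, for the $i$th diagonal entry it suffices to keep the term $l=\min(j,\ell(i))$.

For a step of level at most $j$, the vector $b$ is supported on coordinates where $E_j=1$. Thus $\langle p,b\rangle=\langle(WE_j)^{1/2}p,\tilde b\rangle$, and the shared block gives
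\[
\sum_{\text{levels}\,\le j}\langle p,b\rangle^2\le n\,(5\cdot2^{-20}+\zeta)\,p\T WE_j\,p .
\]
This proves (2) with $c_1=\frac1{16000}-5\cdot2^{-20}-10^{-5}>0$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:main}}

Let $n=C_2M$, where $C_2\ge C_1$ is a large absolute integer, and take the list from Proposition~\ref{prop:sample}. It carries $N_1\le2n$ nodes. Each leverage that occurs below is $O(M/n)$ with an absolute implied constant. A single choice of $C_2$ therefore makes all of them smaller than $\eta/40$.

\emph{The initial convex set.} By Proposition~\ref{prop:sample}(1) and \eqref{eq:point}, the arcs satisfy the hypotheses of Proposition~\ref{prop:absorb} with $G=n\Lambda/20$. We obtain an admissible pair $(K_0,\delta^2\pi^{-2}n\Lambda/20)$.

\emph{Growth.} Apply Lemma~\ref{lem:growth} to the step vectors, in order of increasing level. Steps of level $0$ have leverage $O(M/n)$, by \eqref{eq:steplev} and $WE_0\preceq\Lambda$. Once all steps of level at most $j$ have been processed, Proposition~\ref{prop:sample}(2) shows that the current matrix dominates $\pi^{-2}c_1nWE_j$. Since $E_{j+1}\preceq4E_j$, the steps of level $j+1$ also have leverage $O(M/n)$.

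We end with an admissible pair $(K,\pi^{-2}c_1nWE_J)$ such that
\[
K\subset K_0+\sum_{\mathrm{steps}}\{\pm v\}.
\]
The right side is compact, so it also contains $\overline K$. By Proposition~\ref{prop:absorb} and the definition of a step,
\begin{equation}\label{eq:cover}
\text{every vector in }\mathbf c+\overline K\text{ is a sum of $N_1$ vectors }\varphi(x),\ x\in X .
\end{equation}

\emph{Rounding.} Put $C_0=4C_2$, so that $\nu\ge4n\sigma$. By Proposition~\ref{prop:sample}(3), there is a measure $\nu_1\ge0$ of mass at most $2n$ with $\int\varphi\,d\nu_1=-\mathbf c$. The measure
\[
\nu'=\nu+\nu_1-\bigl(N_1+\nu_1(X)\bigr)\sigma
\]
is nonnegative and has integer mass $N-N_1$. It satisfies $\int\varphi\,d\nu'=\int\varphi\,d\nu-\mathbf c$. By Carath\'eodory's theorem, we may replace $\nu'$ by a finitely supported measure with the same mass and the same moments.

By \eqref{eq:last}, every difference $\varphi(x)-\varphi(x')$ has leverage $O(M/n)$ with respect to $\pi^{-2}c_1nWE_J$. Corollary~\ref{cor:round}(2), with a single group, gives points $x_1,\dots,x_{N-N_1}$ such that
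\[
\int\varphi\,d\nu-\sum_{i\le N-N_1}\varphi(x_i)\in\mathbf c+\overline K .
\]
By \eqref{eq:cover}, the left side is a sum of $N_1$ further vectors $\varphi(x_i)$. The resulting $N$ points reproduce $\int\varphi\,d\nu$. They also reproduce the integral of the constant function, since $\nu(X)=N$. \qed

\section{Conclusion}

On every closed connected Riemannian manifold of dimension at least two, equal weights asymptotically cost at most an absolute factor over Carath\'eodory's bound. For a probability measure that dominates $m\sigma$, the same holds with the additional factor $1/m$. The geometry enters the final statement only through the threshold $L_0$.

The constant $C_0$ produced by the proof is very large. The theorem does not reach the parameter count $D_L/d$, because each node moves along only one geodesic. It also does not settle Kane's conjecture for arbitrary invariant spaces on homogeneous spaces, because the bounds \eqref{eq:point} use the fact that low frequencies form a small part of $\Pi_L$.

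\end{document}
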